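\documentclass[11pt,oneside,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\SSu}{\mathrm{SS}}
\newcommand{\dSS}{\dot{\mathrm{SS}}}
\newcommand{\eps}{\varepsilon}

\title{Leray's principle for the ramified Cauchy problem\\ and resurgence of WKB solutions in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Presentation}

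The Borel transformation turns a singularly perturbed differential equation into a holomorphic partial differential equation. For example,
\begin{equation}\label{airy}
\frac{d^2\Phi}{dz^2}-\frac{z}{\eps^2}\Phi=F(z)\Phi
\qquad\text{becomes}\qquad
\frac{\partial^2u}{\partial z^2}-z\frac{\partial^2u}{\partial\xi^2}=F(z)u .
\end{equation}
Rasoamanana \cite{Ra} constructed solutions $u$ which extend to the universal covering of the complement of the cusp $9\xi^2=4z^3$. They do so near the origin if $F$ is holomorphic there, and in all of $\C^2$ if $F$ is entire. He deduced the resurgence of a family of WKB solutions $\Phi$. The cusp is the characteristic curve through the turning point, and it does not depend on $F$.

This is an instance of the principle which Leray \cite{Ler} set as the main goal of his work on the Cauchy problem: \emph{the singularities of the solution lie on the characteristics which issue from the singularities of the data or are tangent to the initial hypersurface}. The resurgence of WKB solutions predicted by Voros \cite{Vo} and \'Ecalle \cite{Ec} is the same principle for the Borel transform of the Schr\"odinger equation; see \cite{GT,Ni}.

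Locally, the principle was proved for holomorphic data near a non-exceptional characteristic point \cite{Ler,GKL}. Hamada, Leray and Wagschal \cite{Ha,HLW} proved it for data ramified around a smooth hypersurface of a non-characteristic initial hypersurface, when the characteristics have constant multiplicity. Leichtnam allowed a right-hand side ramified around these characteristics \cite{Le90}, and treated data with algebraic singularities along a swallowtail \cite{Le93}. D'Agnolo and Schapira \cite{DS} gave a sheaf-theoretic approach to such results. There are also theorems for particular classes of operators, for instance \cite{Wa,Ca}. Globally, the known cases include second order equations with data on a quadric \cite{Jo} and the theory of Sternin and Shatalov for constant coefficients \cite{SS}; see the discussion in \cite{Lu}. To our knowledge, no general theorem covers data ramified around an arbitrary analytic set, even locally and for operators of principal type.

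In this article we prove Leray's principle for such data, in any dimension. Let $X$ be a connected complex manifold of dimension $n\ge2$ and $P$ a linear holomorphic differential operator on $X$. We fix the following objects.
\begin{itemize}
\item A holomorphic function $\sigma$ on $T^*X$, homogeneous of degree $m\geq1$ in the fibres, whose zero set $V$ contains that of the principal symbol of $P$. Typically $\sigma$ is the principal symbol with its repeated factors removed. Its Hamiltonian flow in complex time is denoted by $\varphi_s$.
\item Two hypersurfaces $S$ and $Y$ of $X$, possibly singular. $Y$ may be empty.
\item A nowhere dense analytic subset $T$ of $S$ which contains $S\cap Y$, the singular points of $S$, and the points where the conormal to $S$ lies in $V$.
\item A complex Whitney stratification of $X$ adapted to $S,T,Y$, whose strata outside $T\cup Y$ are the components of $S\setminus T$ and of $X\setminus(S\cup Y)$. We write $\Lambda$ for the union of the conormal bundles to the strata, and $\Lambda'$ for the union of the irreducible components of $\Lambda$ not contained in $V$.
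\end{itemize}
We consider the germ $u$, at a point $y\in S\setminus T$, which solves
\begin{equation}\label{cauchy}
Pu=v,\qquad\text{with prescribed Cauchy data on } S.
\end{equation}
The only assumptions are that $v$ extends analytically along every path of $X\setminus Y$, and the Cauchy data along every path of $S\setminus T$. There is no condition on growth, on monodromy, or on the lower order terms of $P$. We say that $u$ is \emph{ramified around $K$ in $U$} if, whenever $y\in U\setminus K$, it extends analytically along every path of $U\setminus K$ starting at $y$.

Our main result is the following.

\begin{thm}\label{local}
Let $X$ be a neighbourhood of $0$ in $\C^n$, and suppose that $0$ is not exceptional. There is a ball $B$ centred at $0$ in which the short bicharacteristics issued from the non-zero points of $\Lambda'\cap V$ sweep out an analytic set $K_0$. This set has dimension at most $n-1$ and contains no component of $S\cap B$. Every solution of \eqref{cauchy} is ramified around $K_0\cup T\cup Y$ in $B$. The ball depends only on $X$, $\sigma$ and the stratification.
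\end{thm}

The word ``exceptional'' has the following meaning, where $\pi:T^*X\to X$ is the projection.

\begin{defn}\label{exc}
The point $0$ is \emph{exceptional} if there are unit covectors $p_k\in\Lambda'\cap V$ and complex numbers $s_k\neq0$ such that $\pi(p_k)\to0$, $s_k\to0$ and $\pi(\varphi_{s_k}(p_k))=0$.
\end{defn}

This is the counterpart, for a stratification, of Leray's exceptional points \cite{Ler,GKL}, at which the characteristic conoid touches $S$ along a curve. The hypothesis cannot be dropped (Section \ref{examples}). It excludes in particular a singular point of $V$ on $\Lambda'$ above $0$. Our global theorem has no such restriction.

\begin{thm}\label{global}
For every $X$ and $P$, every solution of \eqref{cauchy} is ramified around $T\cup Y\cup\overline{\pi(\dot\Lambda^\infty)}$ in $X$. Here $\dot\Lambda^\infty$ is the set of non-zero limit bicharacteristic points of Definition \ref{limit}. If the flow $\varphi_s$ is complete, each of these points is of the form
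\begin{equation}\label{malgrange}
\lim_{k\to\infty}\varphi_{s_k}(p_k),\qquad p_k\in\Lambda,\qquad (1+|s_k|)\,\sigma(p_k)\to0 .
\end{equation}
\end{thm}

Condition \eqref{malgrange} plays the role of Malgrange's condition at infinity for polynomial maps. In general the set $\dot\Lambda^\infty$ can be large. When the flow is algebraic it is small.

\begin{thm}\label{alg}
Let $X=\C^n$, and let $S,T,Y$ and the stratification be algebraic. Suppose that $\sigma$ is a polynomial and that $\varphi_s(p)$ is polynomial in $(s,p)$; this holds if $\sigma$ has constant coefficients. Then there is an algebraic set $K\subsetneq\C^n$, containing no component of $S$ and depending only on $\sigma$ and the stratification, around which every solution of \eqref{cauchy} is ramified in $\C^n$.
\end{thm}

The characteristics may have any multiplicities here, and the lower order coefficients are arbitrary entire functions. As an application we obtain the resurgence of WKB solutions of \eqref{airy} and of a class of similar equations in any number of variables, with caustics of any complexity (Theorem \ref{wkb}).

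\subsection{Contents}

Section \ref{sec2} treats the Airy case as a model, and gives two examples which show that our hypotheses are needed. Section \ref{sec3} restates the general problem in terms of sheaves and gives a criterion for analytic continuation.

Section \ref{sec4} contains the proofs of the three theorems. They proceed in two steps.
\begin{enumerate}
\item We construct real non-negative Hamiltonians which vanish on $V$. Their flows fix $V$ pointwise and push the rest of $\Lambda$ away, leaving behind only what lies near the bicharacteristics.
\item We quantize these flows by the theorem of Guillermou, Kashiwara and Schapira \cite{GKS}. The quantization does not change the sheaf of solutions of $P$, and it makes the sheaf carrying the data locally constant away from the characteristics.
\end{enumerate}
Section \ref{sec5} gives applications, and Section \ref{sec6} some open questions. The facts we use about sheaves are stated in the appendix.

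Several ideas are borrowed. Getmanenko and Tamarkin \cite{GT} encode Cauchy data as a morphism of sheaves and factor it through an auxiliary sheaf, which they build by hand for the Schr\"odinger equation. The use of a colimit of non-negative isotopies to force a microsupport into a closed set is due to Kuo \cite{Ku}; see also \cite{KSZ}. The extra real variable of Section \ref{secglobal} is Tamarkin's \cite{Ta}.

\subsection{Conventions}

Points of $T^*X$ are written $p=(x,\zeta)$, and $\theta=\zeta\,dx$. We identify $T^*X$ with the real cotangent bundle by means of $\operatorname{Re}\theta$. A dot above a subset of a cotangent bundle means that the zero section is removed. For a real function $g$, $H_g$ is its real Hamiltonian field. For $a\in\C$, $aH_\sigma$ is the Hamiltonian field of $\operatorname{Re}(a\sigma)$, whose flow at time $\lambda$ is $\varphi_{\lambda a}$.

By homogeneity, $\varphi_{\mu^{1-m}s}(\mu p)=\mu\varphi_s(p)$ for $\mu\in\C^*$. By Cartan's formula, the map $\Psi(s,p)=\varphi_s(p)$ satisfies
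\begin{equation}\label{theta}
\Psi^*\theta=\theta+(m-1)s\,d\sigma+m\sigma\,ds .
\end{equation}
Since $S\setminus T$ is non-characteristic, the non-zero points of $\Lambda\setminus\Lambda'$ lie above $T\cup Y$.

``Sheaf'' means complex of sheaves of $\C$-vector spaces. We work in the stable $\infty$-category $\mathrm{Sh}(X)$ of such complexes, so that cones and fibre products are functorial.

\section{The case of the Airy equation}\label{sec2}

\subsection{The characteristic curve}

For \eqref{airy}, take $\sigma=\zeta^2-z\eta^2$, where $\eta$ is dual to $\xi$. Take $S=\{z=0\}$, $T=\{0\}$ and $Y=\emptyset$. Then $\dot\Lambda'\cap V$ consists of the covectors $\eta\,d\xi$ at the origin, and their bicharacteristics project to
\[
z=\eta^2s^2,\qquad \xi=-\tfrac23\eta^3s^3 .
\]
So the origin is not exceptional and $K_0$ is the cusp. Theorem \ref{local} shows that all Cauchy data ramified around $\xi=0$ give solutions ramified around the cusp. This remains true if $F(z)u$ is replaced by any holomorphic terms of order at most one.

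The construction in \cite{Ra} quantizes an explicit complex canonical transformation which straightens $V$. No such transformation is available in general. We use real transformations which fix $V$ instead.

\subsection{Two examples}\label{examples}

Both examples are in $\C^3$, with $g$ a nowhere vanishing holomorphic function on the unit disc.

\begin{itemize}
\item Let $P=\partial_1$, $S=\{x_2=x_1x_3\}$ and $T=\{x_2=x_3=0\}$. The solution equal to $g(x_1)$ on $S$ is $g(x_2/x_3)$. If $g$ has the unit circle as natural boundary, the solution has the natural boundary $|x_2|=|x_3|$ in every neighbourhood of $0$. The origin is exceptional because $T$ is a bicharacteristic curve along which $S$ is characteristic.

\item Let $P=(\partial_1+x_3\partial_2)\partial_1-(g'/g)(x_1)\,\partial_1$, $S=\{x_1=0\}$ and $T=\{x_1=x_2=0\}$. The solution with data $u=0$, $\partial_1u=g(0)/x_2$ is
\[
u=\int_0^{x_1}\frac{g(s)\,ds}{x_2-sx_3}.
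\]
Two of its determinations differ by $2\pi i\,g(x_2/x_3)/x_3$, so a natural boundary can again pass through $0$. The origin is exceptional because $(0,dx_2)$ is a singular point of $V$.

For $g(s)=e^s$, Theorem \ref{alg} applies. The bicharacteristics issued from $\dot\Lambda\cap V$ sweep out the surfaces $x_2=0$ and $x_2=x_1x_3$, but $u$ is also singular along $x_3=0$. The limits in \eqref{malgrange} are therefore necessary.
\end{itemize}

\section{The Cauchy problem in the general case}\label{sec3}

\subsection{The data as a morphism of sheaves}

Let $\Sol$ be the complex $\cO_X\xrightarrow{P}\cO_X$, in degrees $0$ and $1$. By (A1) of the appendix, $\SSu(\Sol)\subset V$.

Let $q:Z\to X$ be the universal covering of $X\setminus Y$ based at $y$, followed by the inclusion. Put $\cL=q_!\C_Z$. The function $v$ is holomorphic on $Z$, so it defines a morphism $v:\cL\to\cO_X$. Let $\cS$ be the complex
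\[
\cO_X\oplus\cL\longrightarrow\cO_X,\qquad (w,\ell)\longmapsto Pw-v(\ell),
\]
in degrees $0$ and $1$. There is a distinguished triangle
\begin{equation}\label{triangle}
\Sol\longrightarrow\cS\longrightarrow\cL\xrightarrow{+1}.
\end{equation}
Since $\cL$ is locally constant on $X\setminus Y$, we have $\SSu(\cS)\subset V$ above $X\setminus Y$.

Let $j:\widetilde S\to X$ be the universal covering, based at $y$, of the component of $S\setminus T$ containing $y$. By the Cauchy--Kovalevskaya theorem, $u$ extends to a section of $j^{-1}\cO_X$. The lift of $j$ to $Z$ gives a section $1$ of $j^{-1}\cL$. So $(u,1)\in H^0(\widetilde S;j^{-1}\cS)$. Applying the natural morphism $j^{-1}\to j^![2]$ and adjunction, we obtain
\[
\alpha:\cF\longrightarrow\cS,\qquad\text{where }\cF=j_!\C_{\widetilde S}[-2].
\]
Both $\cF$ and $\cL$ are locally constant on each stratum. By (A2), their microsupports lie in $\Lambda$.

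\subsection{A criterion for analytic continuation}

\begin{defn}
Let $W\subset X\setminus Y$ be open. A \emph{regularization over $W$} is an exact functor $\Theta:\mathrm{Sh}(X)\to\mathrm{Sh}(X)$ with a natural transformation $c:\mathrm{id}\to\Theta$ such that, for every bounded sheaf $M$:
\begin{enumerate}
\item[(R1)] if $\SSu(M)\subset V$, then $c_M:M\to\Theta M$ is an isomorphism;
\item[(R2)] if $\SSu(M)\subset\Lambda$, then $\Theta M$ is locally constant on $W$.
\end{enumerate}
\end{defn}

\begin{prop}\label{criterion}
If $y\in W$ and there is a regularization over $W$, then $u$ extends analytically along every path of $W$ starting at $y$.
\end{prop}

\begin{proof}
Form the fibre product $\cE=\Theta\cF\times_{\Theta\cS}\cS$ of $\Theta\alpha$ and $c_{\cS}$. By naturality of $c$, the morphism $\alpha$ factors as $\cF\to\cE\to\cS$.

The cone of $\cE\to\Theta\cF$ is the cone of $c_{\cS}$. By \eqref{triangle} and (R1), this is the cone of $c_{\cL}:\cL\to\Theta\cL$. The sheaves $\cL$, $\Theta\cL$ and $\Theta\cF$ are locally constant on $W$. Hence so is $\cE$.

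Let $D\subset W$ be a small ball around $y$, and $i:S\cap D\to D$ the inclusion. The base point of $\widetilde S$ singles out a direct summand $i_*\C[-2]$ of $\cF|_D$. On this summand, $\cF\to\cE$ defines a class in $H^0(i^!\cE[2])_y$. By the definition of $\alpha$, its image in $H^0(i^!\cS[2])_y$ is the image of $(u,1)$ under $i^{-1}\cS\to i^!\cS[2]$.

The natural morphism $i^{-1}\to i^![2]$ is an isomorphism on $\cE$, which is locally constant. It is also an isomorphism on $\cS$, by (A3), because $S\cap D$ is non-characteristic. Therefore our class comes from an element $e\in H^0(\cE)_y$, and the image of $e$ in $H^0(\cS)_y$ is $(u,1)$.

As $H^0(\cE)$ is locally constant on $W$, the germ $e$ extends along every path of $W$. Its image under $H^0(\cE)\to H^0(\cS)\to\cO_X$ is the required continuation of $u$.
\end{proof}

\section{Ramification of the solutions}\label{sec4}

\subsection{The local theorem}

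Here $X\subset\C^n$, the point $0$ is not exceptional, and $|\zeta|$ is the Euclidean norm. Fix a closed ball $B_0\subset X$ centred at $0$, and let $B_1$ be the concentric ball of half the radius. Choose $s_0>0$ such that $\varphi_s(p)$ is defined for $|s|\le s_0$ and all unit covectors $p$ above $B_0$. By Definition \ref{exc} we may also assume, for such $p$, that
\begin{equation}\label{noreturn}
p\in\Lambda'\cap V,\quad 0<|s|\le s_0\quad\Longrightarrow\quad\pi(\varphi_s(p))\ne0 .
\end{equation}

\subsubsection{The characteristic set}

\begin{lem}\label{K0}
If $B$ is a small enough ball centred at $0$, the set
\[
K_0=B\cap\{\pi(\varphi_s(p))\;:\;p\in\Lambda'\cap V,\ |p|=1,\ \pi(p)\in B_0,\ |s|\le s_0\}
\]
is analytic in $B$, has dimension at most $n-1$, and contains no component of $S\cap B$.
\end{lem}

\begin{proof}
Let $N$ be the quotient of $\C\times(\dot\Lambda'\cap V)$ by the action $\mu\cdot(s,p)=(\mu^{1-m}s,\mu p)$ of $\C^*$. No component of $\Lambda'$ lies in $V$, so $N$ is an analytic space of dimension at most $n-1$. The conditions $\pi(p)\in B_0$ and $|s||p|^{m-1}\le s_0$ define a compact subset $N_0$ of $N$, near which $\varpi(s,p)=\pi(\varphi_s(p))$ is well defined and holomorphic.

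By \eqref{noreturn}, $\varpi$ does not vanish on the boundary of $N_0$. Choose $B$ disjoint from the image of this boundary. Then $\varpi$ is proper from $N_0\cap\varpi^{-1}(B)$ to $B$, and its image $K_0$ is analytic by Remmert's theorem.

By \eqref{theta}, $\Psi^*\theta$ vanishes on $\C\times(\Lambda'\cap V)$. So at a generic point of a component of $K_0$ of dimension $n-1$, the covector $\varphi_s(p)\in V$ is conormal to that component. The component is therefore characteristic, whereas $S\setminus T$ is not.
\end{proof}

\subsubsection{The real flows}

Put $\rho=|\sigma|/|\zeta|^m$, and for $\delta\ge0$ set
\[
g_\delta=|\zeta|\big(\sqrt{\rho^2+\delta^2}-\delta\big).
\]
This function is non-negative, homogeneous of degree $1$, and zero on $V$. For $\delta>0$ it is smooth on $\dot T^*X$, and its flow fixes $V$ pointwise. For $\delta=0$ it is real analytic outside $V$, and we only use it there. Regarding $g_\delta$ as a function of $\sigma$ and $|\zeta|$, we find
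\begin{equation}\label{field}
H_{g_\delta}=aH_\sigma+bH_{|\zeta|},\qquad
a=\frac{\bar\sigma\,|\zeta|^{1-2m}}{\sqrt{\rho^2+\delta^2}},\qquad |b|\le m\rho .
\end{equation}
In particular $|a|\le|\zeta|^{1-m}$, with equality if $\delta=0$.

\begin{lem}\label{traj}
There are constants $\lambda_*\in(0,s_0/2)$ and $C$, independent of $\delta\geq0$, with the following property. Let $p:[0,\lambda_0]\to\dot T^*X$ be a trajectory of $g_\delta$ with $\lambda_0\le\lambda_*$, $|p(0)|=1$ and $\pi(p(\lambda_0))\in B_1$. Put $s=\int_0^{\lambda_0}a\,d\lambda$. Then the trajectory stays above $B_0$, and
\[
|s|\le2\lambda_0,\qquad |p(\lambda_0)-\varphi_s(p(0))|\le C|\sigma(p(0))| .
\]
If $\delta=0$, then also $|s|\ge\lambda_0/2$.
\end{lem}

\begin{proof}
The field $aH_\sigma$ annihilates $\sigma$. So \eqref{field} gives, above $B_0$ and uniformly in $\delta$,
\[
\Big|\frac{dx}{d\lambda}\Big|\le C',\qquad \Big|\frac{d\zeta}{d\lambda}\Big|\le C'|\zeta|,\qquad \Big|\frac{d\sigma}{d\lambda}\Big|\le C'|\sigma| .
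\]
For $\lambda_*$ small, the trajectory stays above $B_0$, and $|\zeta|$ and $\sigma$ change by factors close to $1$. Hence $|a|\le2$ and $|b|\le C''|\sigma(p(0))|$. If $\delta=0$, then $a=\bar\sigma|\sigma|^{-1}|\zeta|^{1-m}$ stays within $1/2$ of $a(0)$, which has modulus $1$. This gives the bounds on $s$.

The curve $\lambda\mapsto\varphi_{\int_0^\lambda a}(p(0))$ solves the same equation as $p$, with $b$ replaced by $0$. Gronwall's lemma gives the remaining bound.
\end{proof}

\begin{lem}\label{time}
There are $\lambda_0\in(0,\lambda_*)$ and a neighbourhood of $0$ above which no trajectory of $g_0$ issued from $\Lambda'\setminus V$ arrives at time $\lambda_0$.
\end{lem}

\begin{proof}
Let $\Gamma(\lambda,p)$ be the flow of $g_0$. By homogeneity,
\[
\Gamma^*\operatorname{Re}\theta=\operatorname{Re}\theta+g_0\,d\lambda .
\]
Consider the real analytic set of pairs $(\lambda,p)\in(0,\lambda_*)\times(\Lambda'\setminus V)$ with $\pi(\Gamma(\lambda,p))=0$. It is a countable union of connected manifolds, on each of which $p$ stays in the conormal bundle of one stratum. The form $\theta$ vanishes on conormal bundles and on $T^*_0X$, and $g_0>0$. So $d\lambda=0$ on each of these manifolds. Thus only countably many values of $\lambda$ occur, and we choose $\lambda_0$ different from all of them.

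Suppose now that trajectories $p_k$ issued from unit covectors of $\Lambda'\setminus V$ satisfy $\pi(p_k(\lambda_0))\to0$. We may assume $p_k(0)\to p\in\Lambda'$. If $p\notin V$, then $\pi(\Gamma(\lambda_0,p))=0$, contrary to the choice of $\lambda_0$. If $p\in V$, Lemma \ref{traj} gives $\pi(\varphi_s(p))=0$ for some $s$ with $\lambda_0/2\le|s|\le s_0$. This contradicts \eqref{noreturn}.
\end{proof}

\subsubsection{Proof of Theorem \ref{local}}

Choose $B\subset B_1$ small enough for Lemmas \ref{K0} and \ref{time}, and put $K=K_0\cup T\cup Y$. Let $\gamma$ be a path of $B\setminus K$ starting at $y$. Let $\chi\geq0$ be a compactly supported smooth function on $X$, equal to $1$ near $B_0$. For $\delta>0$, let $\Gamma_\delta$ be the flow of $\chi g_\delta$ at time $\lambda_0$. By Lemma \ref{traj}, the trajectories which end above $B$ are trajectories of $g_\delta$.

We claim that for some $\delta>0$ the set $\pi(\Gamma_\delta(\dot\Lambda))$ misses a neighbourhood $W\subset B\setminus K$ of $\gamma$. Otherwise there are $\delta_k\to0$ and unit covectors $p_k\in\Lambda$ such that $\pi(\Gamma_{\delta_k}(p_k))$ tends to a point $x$ of $\gamma$. The points of $\dot\Lambda\setminus\Lambda'$ are fixed and lie above $T\cup Y$, so $p_k\in\Lambda'$ for large $k$. We may assume $p_k\to p\in\Lambda'$. There are two cases.
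\begin{itemize}
\item If $p\notin V$, the trajectories converge to a trajectory of $g_0$ which arrives above $x\in B$ at time $\lambda_0$. This contradicts Lemma \ref{time}.
\item If $p\in V$, Lemma \ref{traj} gives $x=\pi(\varphi_s(p))$ with $|s|\le s_0$. So $x\in K_0$, which is false.
\end{itemize}
This proves the claim.

For this $\delta$, apply Theorem \ref{gks} to the Hamiltonian $\lambda_0\chi g_\delta$. It is non-negative and vanishes on $V$, so the resulting pair $(\Theta,c)$ satisfies (R1). If $\SSu(M)\subset\Lambda$, then $\dSS(\Theta M)\subset\Gamma_\delta(\dot\Lambda)$ has no point above $W$. This is (R2). By Proposition \ref{criterion}, $u$ extends along $\gamma$. \qed

\medskip
Note that $\delta$ depends on $\gamma$, but $B$ does not.

\subsection{The global theorem}\label{secglobal}

\subsubsection{Limit bicharacteristics}

Fix a smooth proper function $r:T^*X\to[0,\infty)$ which is non-decreasing along each ray of each fibre. Any such function may be used. Its role is to let bicharacteristics turn back at infinity when the flow is incomplete.

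\begin{defn}\label{limit}
For $\kappa>0$, let $\Lambda_\kappa$ be the set of limits $\lim_j p_j(1)$, where the $p_j:[0,1]\to T^*X$ are $C^1$ curves with
\[
p_j(0)\in\Lambda,\qquad \frac{dp_j}{d\lambda}=a_j(\lambda)H_\sigma+b_j(\lambda)H_r .
\]
The continuous functions $a_j$ (complex) and $b_j$ (real) are subject to three conditions:
\begin{enumerate}
\item[(i)] the $a_j$ are uniformly bounded, and $b_j\to0$ uniformly;
\item[(ii)] $|a_j\,\sigma(p_j)|\le\kappa$ on $[0,1]$;
\item[(iii)] $|\sigma(p_j)|\le\kappa$ wherever $r(p_j)\le R_j$, for some sequence $R_j\to\infty$.
\end{enumerate}
The set of \emph{limit bicharacteristic points} is $\Lambda^\infty=\bigcap_{\kappa>0}\overline{\Lambda_\kappa}$. It is contained in $V$.
\end{defn}

\begin{lem}\label{complete}
If the flow $\varphi_s$ is complete, every point of $\Lambda^\infty$ has the form \eqref{malgrange}.
\end{lem}

\begin{proof}
Let $p^*=\lim p_j(1)\in\Lambda_\kappa$. By (i) and completeness, the curves $\lambda\mapsto\varphi_{-\int_\lambda^1a_j}(p_j(1))$ stay in a fixed compact set. By Gronwall's lemma, their distance to $p_j$ tends to $0$ uniformly. Hence $\sigma(p_j)\to\sigma(p^*)$ uniformly.

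Along a subsequence, $\int_0^1a_j\to s$ and $p_j(0)\to p\in\Lambda$, so $p^*=\varphi_s(p)$. Conditions (ii) and (iii) give $|s\sigma(p)|\le\kappa$ and $|\sigma(p)|\le\kappa$. Now let $\kappa\to0$.
\end{proof}

\subsubsection{A lemma on direct images}

We add a real variable $t$, with dual variable $\tau$. Let $\mathrm{pr}:X\times(-\infty,1)\to X$ be the projection.

\begin{lem}\label{direct}
Let $G$ be a sheaf on $X\times(-\infty,1)$ which vanishes for $t<-m$, and let $W\subset X$ be open. Suppose that above $W$ the set $\SSu(G)$ has no point with $\tau>0$ and $\zeta\neq0$. Then $\mathrm{pr}_*G$ is locally constant on $W$.
\end{lem}

\begin{proof}
Work in a chart of $W$. Let $D\subset D'$ be relatively compact balls with the same centre $x_0$ and radii $R<R'$. Choose smooth non-increasing functions $\chi_\nu:(-\infty,1)\to[0,1]$, each vanishing near $t=1$, which increase to $1$ pointwise as $\nu\to\infty$. For $0\le\lambda\le1$ put
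\[
U_{\nu,\lambda}=\Big\{(x,t):\ t<1,\ |x-x_0|<R\Big(1-\frac{e^{t-1}}{2\nu}\Big)+\lambda(R'-R)\chi_\nu(t)\Big\}.
\]
The radius has negative derivative in $t$. So the outer conormals to these sets have $\tau>0$ and $\zeta\ne0$, and they avoid $\SSu(G)$. As $\lambda$ varies, the sets change only within a compact part of the support of $G$. By (A4), the restriction $R\Gamma(U_{\nu,1};G)\to R\Gamma(U_{\nu,0};G)$ is an isomorphism.

As $\nu\to\infty$, these two sets increase to $D'\times(-\infty,1)$ and $D\times(-\infty,1)$. Passing to the limit, we see that $R\Gamma(D';\mathrm{pr}_*G)\to R\Gamma(D;\mathrm{pr}_*G)$ is an isomorphism.

For $x$ close to $x_0$, choose four nested balls, the largest being $D'$, whose centres are alternately $x_0$ and $x$. Any two consecutive restriction maps have an invertible composite, so all three are invertible. Therefore $R\Gamma(D';\mathrm{pr}_*G)\to(\mathrm{pr}_*G)_x$ is an isomorphism for all $x$ near $x_0$.
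\end{proof}

\subsubsection{Proof of Theorem \ref{global}}

Let $W$ be the complement of $T\cup Y\cup\overline{\pi(\dot\Lambda^\infty)}$. By Proposition \ref{criterion} and Lemma \ref{complete}, it suffices to construct a regularization over $W$.

\paragraph{1. The Hamiltonians.} For $k\ge1$ and $w\geq0$, put
\[
\kappa_k=2^{1-k},\qquad N_k=\exp(4^k),\qquad f_k(w)=2^{-k}\log\Big(1+\frac{N_kw}{1+w}\Big).
\]
Each $f_k$ is bounded, and so is $\sqrt w\,f_k'(w)$. We have $f_k\le f_{k+1}$, because $N_{k+1}\ge2N_k+N_k^2$. Moreover
\begin{equation}\label{fk}
0\le2wf_k'(w)\le\kappa_k,\qquad\text{and}\qquad f_k(w)\le k\ \Longrightarrow\ w\le\kappa_k^2 .
\end{equation}
The implication holds because $f_k(w)\le k$ gives $w/(1+w)\le\exp(k2^k-4^k)\le\exp(-2^k)$.

We set
\[
h_0=0,\qquad h_k=\chi_k(r)\,f_k(|\sigma|^2),
\]
where $\chi_k:[0,\infty)\to[0,1]$ is smooth, non-increasing, compactly supported, and equal to $1$ on $[0,k]$ and on the support of $\chi_{k-1}$. Thus $h_k\le h_{k+1}$, and $h_k$ has compact support and vanishes on $V$. Its field is $aH_\sigma+bH_r$, with
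\[
a=2\chi_k(r)f_k'(|\sigma|^2)\,\bar\sigma,\qquad b=\chi_k'(r)f_k(|\sigma|^2).
\]
Fix a distance on $T^*X$. We can choose the $\chi_k$ successively so that the following holds.
\begin{itemize}
\item[$(*)$] If a trajectory $p:[0,1]\to T^*X$ of $h_k$ satisfies $p(0)\in\Lambda$, $h_k(p)\le k$ and $r(p(1))\le k$, then $p(1)$ is within distance $1/k$ of $\Lambda_{\kappa_k}$.
\end{itemize}
Indeed, fix $k$, and try a sequence of cut-off functions equal to $1$ on $[0,R_j]$, with $R_j\to\infty$ and derivatives tending uniformly to $0$. Suppose that $(*)$ fails for each of them, with a trajectory $p_j$. By \eqref{fk}, these trajectories satisfy (i), (ii) and (iii) with $\kappa=\kappa_k$. Their endpoints lie in a compact set, so a subsequence converges to a point of $\Lambda_{\kappa_k}$. This is a contradiction.

\paragraph{2. The functor.} On $\dot T^*(X\times\R)$ define $\tilde h_k=\tau\,h_k(x,\zeta/\tau)$ for $\tau>0$, and $\tilde h_k=0$ for $\tau\le0$. This function is smooth and homogeneous, since $h_k$ has compact support. Its flow $\Gamma_k^\lambda$ is complete and fixes the points with $\tau\le0$.

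On $\{\tau=1\}$, the point $(x,\zeta)$ follows the flow of $h_k$, and $dt/d\lambda=h_k-Eh_k$, where $E$ is the real Euler field of the fibres. We have $Er\ge0$, $\chi_k'\le0$ and $E|\sigma|^2=2m|\sigma|^2$. So \eqref{fk} gives $Eh_k\le m\kappa_k\le m$. As $h_k$ is constant along trajectories,
\begin{equation}\label{height}
t(1)-t(0)\ge h_k-m .
\end{equation}

The isotopy $(\Gamma_k^\lambda)^{-1}\Gamma_{k+1}^\lambda$ is generated by $(\tilde h_{k+1}-\tilde h_k)\circ\Gamma_k^\lambda$. This Hamiltonian is non-negative and vanishes where $(x,\zeta)\in V$. Let $\mathrm{id}\to\Theta_k$ be its quantization, given by Theorem \ref{gks}. Put
\[
Q_0=\mathrm{id},\qquad Q_{k+1}=Q_k\Theta_k,\qquad Q=\operatorname{colim}_kQ_k ,
\]
the transition morphisms being induced by $\mathrm{id}\to\Theta_k$. For a sheaf $M$ on $X$, put $\widetilde M=M\boxtimes\C_{[0,\infty)}$ and
\[
\Theta M=\mathrm{pr}_*\big((Q\widetilde M)|_{t<1}\big).
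\]
Since $\mathrm{pr}_*(\widetilde M|_{t<1})=M$, the morphism $\mathrm{id}\to Q$ gives $c:\mathrm{id}\to\Theta$.

If $\SSu(M)\subset V$, every $\widetilde M\to\Theta_k\widetilde M$ is an isomorphism. So is $\widetilde M\to Q\widetilde M$, and (R1) holds.

\paragraph{3. The microsupport.} Let $\SSu(M)\subset\Lambda$. Every point of $\SSu(\widetilde M)$ has $(x,\zeta)\in\Lambda$, $t\ge0$ and $\tau\ge0$. Also
\[
\dSS(Q_k\widetilde M)=\Gamma_k^1\big(\dSS(\widetilde M)\big).
\]
By \eqref{height}, this set lies in $\{t\ge-m\}$. So $Q_k\widetilde M$ is locally constant on $\{t<-m\}$.

It vanishes for $t\ll0$. Indeed, each of our isotopies moves $t$ by a bounded amount. So for $t\ll0$ the family of sheaves in Theorem \ref{gks} is locally constant, and it is zero at time $0$. Hence all the $Q_k\widetilde M$ vanish for $t<-m$, and so does $Q\widetilde M$.

Now take a point of $\SSu(Q\widetilde M)$ with $\tau=1$ and coordinates $(x,\zeta,t)$. By (A5), it is a limit of points $(x_k,\zeta_k,t_k)$ of $\SSu(Q_k\widetilde M)\cap\{\tau=1\}$, along a subsequence $k\to\infty$. Each $(x_k,\zeta_k)$ is the endpoint of a trajectory of $h_k$ issued from $\Lambda$. By \eqref{height}, $h_k\le t_k+m$ on this trajectory.

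So $(*)$ applies for large $k$, and $(x_k,\zeta_k)$ is within $1/k$ of $\Lambda_{\kappa_k}$. The sets $\Lambda_\kappa$ decrease with $\kappa$, and therefore $(x,\zeta)\in\Lambda^\infty$. If $x\in W$, this forces $\zeta=0$. Lemma \ref{direct} now gives (R2). \qed

\subsection{Algebraic flows}

\begin{proof}[Proof of Theorem \ref{alg}]
Let $Z\subset T^*\C^n\times\C^2$ be the closure of the image of the polynomial map
\[
\C\times\Lambda\ni(s,p)\longmapsto\big(\varphi_s(p),\ \sigma(p),\ s\sigma(p)\big).
\]
It is an algebraic set. Call $A$ and $A'$ the last two coordinates, and regard $Z_0=Z\cap\{A=A'=0\}$ as a subset of $T^*\C^n$. It is algebraic, conic and contained in $V$. By Lemma \ref{complete}, it contains $\Lambda^\infty$.

We show that $\theta$ vanishes on the regular part of $Z_0$. It suffices to treat the contribution $Z_i$ to $Z$ of each irreducible component $\Lambda_i$ of $\Lambda$.

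If $\Lambda_i\subset V$, then $\theta$ vanishes on $Z_i$ by \eqref{theta}. Otherwise $A$ is not identically zero on the irreducible variety $Z_i$, and \eqref{theta} becomes
\[
\theta=m\,dA'-A'\,\frac{dA}{A}\qquad\text{on } Z_i .
\]
Take a resolution of $Z_i$ in which the preimage of $\{A=A'=0\}$ is a divisor. At a generic point of a component $\{w=0\}$ of this divisor, $A=w^kA_1$ with $A_1$ invertible, and $A'=wA_1'$ with $A'_1$ holomorphic. Then
\[
\theta=m\,d(wA_1')-kA_1'\,dw-wA_1'\,\frac{dA_1}{A_1},
\]
which restricts to zero on $\{w=0\}$. The divisor maps onto $Z_i\cap\{A=A'=0\}$, so the assertion follows.

Thus $Z_0$ is isotropic and has dimension at most $n$. Since it is conic, $\pi(\dot Z_0)$ is algebraic of dimension at most $n-1$. As in Lemma \ref{K0}, its components of dimension $n-1$ are characteristic. By Theorem \ref{global}, we may take $K=T\cup Y\cup\pi(\dot Z_0)$.
\end{proof}

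\section{Applications}\label{sec5}

\subsection{Recognizing non-exceptional points}

\begin{prop}\label{crit}
The point $0$ is not exceptional in either of the following cases.
\begin{enumerate}
\item For every $p\in\dot\Lambda'\cap V$ above $0$, the vector $\partial_\zeta\sigma(p)$ lies outside the tangent cone of $\pi(\dot\Lambda'\cap V)$ at $0$.
\item $n=2$, and for no $p\in\dot\Lambda'\cap V$ above $0$ is the curve $s\mapsto\pi(\varphi_s(p))$ constant.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(s_k,p_k)$ be as in Definition \ref{exc}, with $p_k\to p$. Then $-\pi(p_k)/s_k\to\partial_\zeta\sigma(p)$, which is excluded in the first case. If $n=2$, the image of $\dot\Lambda'\cap V$ in the projective cotangent bundle is discrete. So $p_k$ is proportional to $p$ for large $k$. The zeros of $s\mapsto\pi(\varphi_s(p))$ then accumulate at $0$, and this curve is constant.
\end{proof}

Suppose that $S$ is smooth and non-characteristic, that $T$ is a smooth hypersurface of $S$, and that the characteristics have constant multiplicity. Take for $\sigma$ the reduced symbol. Then the bicharacteristics are transverse to $S$, and the first case applies. It still applies if $Y$ is the union of the characteristic hypersurfaces through $T$, since their conormals do not belong to $\Lambda'$. Theorem \ref{local} thus contains the continuation theorems of \cite{HLW} and \cite{Le90}.

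\subsection{Resurgence of WKB solutions in several variables}

Consider, for $x\in\C^n$ with $n\geq1$, the equation
\begin{equation}\label{semi}
\sum_{|\alpha|+l\le m}c_{\alpha,l}(x)\,\eps^{-l}\partial_x^\alpha\Phi=0,
\end{equation}
in which the coefficient of $\partial_1^m$ is $1$. Its classical Hamiltonian is
\[
\sigma_0(x,\zeta)=\sum_{|\alpha|+l=m}c_{\alpha,l}(x)\,\zeta^\alpha .
\]
Write $x=(x_1,x')$. We fix a phase $\phi_0(x')$ and amplitudes $b_0(x'),\dots,b_{m-1}(x')$.

Let $x^0$ be a point of $\{x_1=0\}$ at which $\sigma_0(x^0;\zeta_1,-d\phi_0)$ has $m$ distinct roots $\zeta_1$. Near $x^0$, the equation $\sigma_0(x,-d\phi)=0$ has $m$ solutions $\phi_j$ equal to $\phi_0$ on $\{x_1=0\}$. By the transport equations and Vandermonde's determinant, \eqref{semi} has unique formal WKB solutions
\[
\Phi_j=e^{-\phi_j/\eps}\sum_{k\ge0}a_{j,k}(x)\,\eps^k
\quad\text{such that}\quad
\sum_{j=1}^m(\eps\partial_1)^l\Phi_j\Big|_{x_1=0}=b_l\,e^{-\phi_0/\eps}\quad(0\le l<m).
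\]
Uniqueness persists if finitely many negative powers of $\eps$ are allowed. The \emph{minor}, or Borel transform, of $\Phi_j$ is
\[
\widehat\Phi_j(x,\xi)=\sum_{k\ge1}a_{j,k}(x)\,\frac{(\xi-\phi_j(x))^{k-1}}{(k-1)!}.
\]
Let $P$ be the operator on $\C^{n+1}$ obtained by replacing $\eps^{-1}$ with $\partial_\xi$ in \eqref{semi}. Its principal symbol is $\sigma=\eta^m\sigma_0(x,\zeta/\eta)$. Put $S=\{x_1=0\}$, $T=\{x_1=0,\ \xi=\phi_0(x')\}$ and $Y=\emptyset$.

\begin{thm}\label{wkb}
\begin{enumerate}
\item Suppose that the $c_{\alpha,l}$ and $b_l$ are entire, that $\sigma_0$ and $\phi_0$ are polynomials, and that the Hamiltonian flow of $\sigma_0$ is polynomial. Then there is an algebraic hypersurface $\mathcal C\subset\C^{n+1}$, depending only on $\sigma_0$ and $\phi_0$, such that each $\widehat\Phi_j$ extends to the universal covering of $\C^{n+1}\setminus\mathcal C$. In particular, for generic $x$ the series $\Phi_j$ are resurgent, with singularities above a finite set of values of $\xi$.
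\item Suppose instead that all the data are holomorphic near $x=0$, that $\phi_0(0)=0$, and that the origin of $\C^{n+1}$ is not exceptional. Then, for $x^0$ near $0$, each $\widehat\Phi_j$ extends to the universal covering of $B\setminus(K_0\cup T)$, with $B$ and $K_0$ as in Theorem \ref{local}.
\end{enumerate}
\end{thm}

\begin{proof}
Let $u$ solve $Pu=0$ with the polar data
\[
\partial_1^lu\big|_S=\partial_\xi^l\Big(\frac{b_l}{\xi-\phi_0}\Big),\qquad 0\le l<m .
\]
Near $(x^0,\phi_0(x^0))$ the characteristics issued from $T$ are simple. By Hamada's theorem \cite{Ha},
\[
u=\sum_{j=1}^m\big(R_j+G_j\log(\xi-\phi_j)\big)+G_0,
\]
where the $G_j$ are holomorphic, and $R_j$ is meromorphic with poles on $\xi=\phi_j$ only.

Apply to the $j$-th term the formal Laplace transformation which kills holomorphic functions and sends
\[
\partial_\xi^l\frac1{\xi-\phi_j}\longmapsto\eps^{-l}e^{-\phi_j/\eps},\qquad
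\frac{(\xi-\phi_j)^{k-1}}{(k-1)!}\log(\xi-\phi_j)\longmapsto\eps^ke^{-\phi_j/\eps}.
\]
It commutes with $\partial_x$, with multiplication by functions of $x$, and with restriction to $S$. It turns $\partial_\xi$ into $\eps^{-1}$. So it produces formal solutions of \eqref{semi} with the same initial conditions as the $\Phi_j$. By uniqueness, $G_j=\widehat\Phi_j$. In particular $2\pi i\,\widehat\Phi_j$ is the difference of two determinations of $u$, related by a small loop around $\xi=\phi_j$.

The second assertion now follows from Theorem \ref{local}. For the first, we check that the flow of $\sigma$ is polynomial. The variable $\eta$ is conserved. For $\eta\neq0$, the point $(x,\zeta/\eta)$ follows the flow of $\sigma_0$ with time $\eta^{m-1}s$, and $d\xi/ds$ is a polynomial in $(x,\zeta,\eta)$. So a power of the derivation $H_\sigma$ annihilates all coordinates where $\eta\ne0$, hence everywhere. Theorem \ref{alg} applies, and we take for $\mathcal C$ a hypersurface containing $K$.
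\end{proof}

The first assertion applies whenever $\sigma_0$ is the sum of a polynomial in $\zeta$ and an affine function of $x$. An example is
\[
\Delta\Phi-\frac{x_1}{\eps^2}\Phi=\Big(\frac{F_1(x)}{\eps}+F(x)\Big)\Phi,
\]
with arbitrary entire functions $F_1$ and $F$. We compare this with earlier results.
\begin{itemize}
\item The case $n=1$, $F_1=0$ is the equation of \cite{Ra}. There, a different normalization, at the turning point, is used.
\item The results of \cite{GT,Ni} concern one variable and much more general potentials. They are not consequences of Theorem \ref{wkb}. In several variables, the above equation does not in general reduce to ordinary differential equations.
\end{itemize}

\subsection{Turning points of higher order}

The construction of solutions ramified around the characteristic curve at a turning point of order $k$ is posed as a problem in \cite[\S6.1]{Ra}. For $k\ge2$ the origin is exceptional, and for $k\ge3$ the flow is incomplete. Theorem \ref{global} still solves the problem for entire coefficients.

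\begin{thm}
Let $k\geq1$, and let $P=\partial_z^2-z^k\partial_\xi^2+P_1$, where $P_1$ has order at most $1$ and entire coefficients. Every solution of $Pu=0$ whose Cauchy data on $\{z=0\}$ are ramified around $\xi=0$ is ramified in $\C^2$ around the curve
\[
(k+2)^2\xi^2=4z^{k+2}.
\]
\end{thm}

\begin{proof}
Take $\sigma=\zeta^2-z^k\eta^2$, $S=\{z=0\}$, $T=\{0\}$, and $r=\log(1+|z|^2+|\xi|^2+|\zeta|^2+|\eta|^2)$. The function $w=2z\zeta+(k+2)\xi\eta$ vanishes on $\Lambda$ and satisfies $H_\sigma w=4\sigma$. As $w$ is quadratic, $H_rw$ is bounded.

By (i) and (ii) of Definition \ref{limit}, $|w|\le4\kappa$ on $\Lambda_\kappa$. So $\sigma=w=0$ on $\Lambda^\infty$. At a non-zero covector, $\sigma=0$ implies $\eta\ne0$. Eliminating $\zeta/\eta$ gives the equation of the curve.
\end{proof}

\subsection{Possible extensions}

Sections \ref{sec3} and \ref{sec4} use only two properties of $P$: the Cauchy--Kovalevskaya theorem on $S\setminus T$, and the inclusion $\SSu(\Sol)\subset V$. So Theorems \ref{local}, \ref{global} and \ref{alg} hold, with the same proofs, for a square system whose principal symbol is invertible outside $V$.

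\section{Directions for research}\label{sec6}

\subsection{Exceptional points}

The examples of Section \ref{examples} show that Theorem \ref{local} cannot hold at every exceptional point. It may still hold when the singular points of $V$ are isolated on each bicharacteristic, as at a turning point of higher order. We have treated that example only for entire coefficients.

\subsection{Endless continuation and summability}

Theorem \ref{global} involves the closure of the set of all limit bicharacteristics. For a general polynomial potential the periods may be dense, and the theorem then gives nothing. One would like a filtered version, in which a path of bounded length sees only bicharacteristics of bounded length. Our method also gives no growth estimates, so it says nothing about Borel summability.

\appendix
\section{Appendix: microsupport and quantization}

We write $\SSu(M)$ for the microsupport of a sheaf $M$ on a real manifold \cite[Ch.~V]{KS}. It is a closed conic set, and it satisfies the triangle inequality. The sheaf $M$ is locally constant on an open set if and only if $\dSS(M)$ has no point above that set. We use the following facts.

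\begin{enumerate}
\item[(A1)] The microsupport of $\cO_X\xrightarrow{P}\cO_X$ is contained in the zero set of the principal symbol of $P$ \cite[Th.~11.3.3]{KS}. This is the sheaf form of Zerner's theorem \cite{Ze}.

\item[(A2)] Suppose that the cohomology sheaves of a bounded sheaf $M$ are locally constant, of any rank, on the strata of a complex Whitney stratification. Then $\SSu(M)$ lies in the union of the conormal bundles to the strata \cite[Prop.~8.4.1]{KS}. For complex stratifications, Whitney's conditions are equivalent to the $\mu$-condition used there \cite{Te,Tr}.

\item[(A3)] Let $i$ be the inclusion of a smooth complex hypersurface whose conormal bundle does not meet $\dSS(M)$. Then $i^{-1}M\to i^!M[2]$ is an isomorphism \cite[Prop.~5.4.13]{KS}.

\item[(A4)] Let $U_\lambda=\{g_\lambda<0\}$, $0\le\lambda\le1$, be an increasing family of open sets, defined by a $C^1$ family of functions. Suppose that $\overline{U_1\setminus U_0}$ meets the support of $M$ in a compact set, and that $dg_\lambda$ is non-zero and lies outside $\SSu(M)$ on $\{g_\lambda=0\}$. Then $R\Gamma(U_1;M)\to R\Gamma(U_0;M)$ is an isomorphism. This is the non-characteristic deformation lemma \cite[Prop.~2.7.2]{KS}.

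\item[(A5)] For a sequence $M_1\to M_2\to\cdots$ and every $k_0$,
\[
\SSu(\operatorname{colim}M_k)\subset\overline{\textstyle\bigcup_{k\ge k_0}\SSu(M_k)}.
\]
This follows from the corresponding bound for direct sums \cite[\S3]{GV}.
\end{enumerate}
Only (A4) and (A5) are applied to complexes which may fail to be locally bounded. For that case see \cite{RS,GV}.

\begin{thm}[{\cite[Th.~3.7 and Prop.~4.8]{GKS}}]\label{gks}
Let $\mathcal X$ be a real manifold and $I\supset[0,1]$ an open interval. Let $h_\lambda$, $\lambda\in I$, be a smooth family of functions on $\dot T^*\mathcal X$, homogeneous of degree $1$, whose flow $\Gamma^\lambda$ exists for all $\lambda\in I$. There is a sheaf $\cK$ on $\mathcal X\times\mathcal X\times I$, equal at $\lambda=0$ to the constant sheaf on the diagonal, with the following properties. Here $M$ is any locally bounded sheaf on $\mathcal X$.
\begin{enumerate}
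\item The family $\cK\circ M$ on $\mathcal X\times I$ is locally bounded, and
\[
\dSS(\cK\circ M)\subset\big\{\big(\Gamma^\lambda(p);\ \lambda,\,-h_\lambda(\Gamma^\lambda(p))\big):\ p\in\dSS(M)\big\}.
\]
\item The functor $\Theta M=\cK|_{\lambda=1}\circ M$ satisfies $\dSS(\Theta M)=\Gamma^1(\dSS(M))$.
\item If $h\ge0$, there is a morphism $\cK|_{\lambda=0}\to\cK|_{\lambda=1}$, hence a natural transformation $c:\mathrm{id}\to\Theta$.
\end{enumerate}
\end{thm}

The morphism in the third assertion is obtained by restricting sections over $[0,1]$ to the two endpoints, the restriction to $0$ being invertible. Suppose that $h\ge0$ and that every $h_\lambda$ vanishes on $\dSS(M)$. Then $dh_\lambda$ vanishes there too, so $\dSS(M)$ is fixed pointwise. By the first assertion, $\cK\circ M$ is constant in $\lambda$. Therefore $c_M$ is an isomorphism. This is the form in which the theorem gives (R1).

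\end{document}
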